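# Univariate Convex Regression Without Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise behavior of the least squares estimator (LSE) of a univariate convex regression function, assuming only convexity and errors with finite variance. A finite sample bound shows that the LSE attains the local minimax benchmark of Cai and Low at every convex function. We then approximate the law of the LSE and its derivative, uniformly over all convex functions, by that of an invelope of integrated Brownian motion with a general convex drift. We prove that this invelope exists, is unique, and is a cubic spline with isolated knots. For a fixed regression function that is not locally affine, the localized LSE converges as a process on the line if and only if the function is regularly varying with balanced sides.

## 1. Introduction

Suppose that
$$Y_i=\mu(x_i)+\varepsilon_i,\qquad i=1,\dots,n,$$
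where $\mu:(0,1)\to\mathbb R$ is convex. We make one assumption throughout.

**(A)** The errors are i.i.d. from a fixed law with mean $0$ and variance $\sigma^2\in(0,\infty)$. Either $x_i=i/(n+1)$, or the $x_i$ are i.i.d. uniform and independent of the errors.

The LSE $\hat\mu_n$ minimizes $\sum_i(Y_i-\psi(x_i))^2$ over convex $\psi$. We interpolate its fitted values linearly and extend the two outer pieces to $(0,1)$. Derivatives are taken from the right.

The pointwise rate $n^{-2/5}$ is due to Mammen [Ma91]. Groeneboom, Jongbloed and Wellner [GJW01a, GJW01b] found the limit law when $\mu''(x)>0$. Ghosal and Sen [GS16] treated two further cases, under an exponential moment condition: the first nonzero derivative beyond $\mu'$ has even order $r$, or $\mu$ is affine near $x$. For $r>2$ they assume existence and uniqueness of the limit process; see also [BRW09]. Chen and Wellner [CW16] studied the affine case for a variant of the LSE. At endpoints of an affine region they obtained rates within a factor $\sqrt{\log\log n}$ of optimal. Deng, Han and Sen [DHS20] derived pivotal limits in the smooth case with sub-Gaussian errors.

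We treat all convex functions at once. The relevant scale is
$$h_n=h_n(\mu,x)=\sup\Big\{r<\min(x,1-x):\ \mu(x+r)+\mu(x-r)-2\mu(x)\le \frac{\sigma}{\sqrt{nr}}\Big\}.$$
For fixed $\mu$ and $x$ we always have $nh_n\to\infty$. Our results are as follows.

* The error $\hat\mu_n(x)-\mu(x)$ has exact order $\sigma/\sqrt{nh_n}$, which is the local minimax rate (Theorems 3.1 and 4.3).
* The joint law of $\hat\mu_n(x)$ and $\hat\mu_n'(x)$ is approximated by an invelope law, uniformly in $\mu$ and $x$, as $nh_n\to\infty$ (Theorem 4.3, the main result).
* The invelope exists and is unique for every convex drift, and its touch points are isolated (Theorem 4.1). To our knowledge, isolation was open even for the process of [GJW01a].
* For fixed $\mu$ we characterize when the localized LSE has a limit process on $\mathbb R$ (Theorem 5.1).

The local benchmark and its description by second differences come from Cai and Low [CL15], who attained it with a specially constructed estimator. In isotonic regression, where a min–max formula is available, analogous bounds are in [MW00, Zh02, Ca11] and general drifts are in [MSK23]. Our perturbation arguments descend from [Ma91, GJW01b, DFJ04]. The uniqueness proof combines the sign inequality used in [GJW01a] with a Caccioppoli cutoff. The count of knots localizes the degrees of freedom identity of [MW00].

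Section 2 gives a characterization shared by the LSE and its limits. Sections 3 and 4 treat rates and distributions, and Section 5 specializes to particular regression functions. Several proofs are deferred to Appendix A. The letter $C$ denotes absolute constants that may change from line to line.

## 2. Characterization of the LSE and its limits

A *drift* is a convex function $g$ on an open interval $I=(a,b)$, other than an affine function on all of $\mathbb R$. We set $g=+\infty$ off $I$. For $t\in I$ let
$$\Delta_g(t,r)=g(t+r)+g(t-r)-2g(t),\qquad h_g(t)=\sup\{r>0:\sqrt r\,\Delta_g(t,r)\le1\}.$$
When $t\pm r\in I$ we have $\Delta_g(t,r)=\int(r-|s-t|)_+\,dg'(s)$. It follows that $0<h_g<\infty$ and
$$h_g(t)\le\min\{\operatorname{dist}(t,\partial I),\ h_g(s)+|t-s|\},\qquad s,t\in I. \tag{2.1}$$

**Definition 2.1.** Let $\lambda$ be a locally finite measure and $S$ a càdlàg function on $I$. A pair $(f,D)$ *solves* $(g,\lambda,S)$ if the following hold, with $e=f-g$ and $Z=\{t\in I:D(t)=0\}$.

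* **(S1)** $f$ is convex, $D\ge0$, and $D$ is a primitive of a function $D'$ satisfying
$$D'(t)-D'(s)=\int_{(s,t]}e\,d\lambda-\{S(t)-S(s)\},\qquad s<t.$$
* **(S2)** $f$ is affine on each component of $I\setminus Z$. We call these components *gaps*.
* **(S3)** Points with $D(t)=D'(t-)=D'(t)=0$ accumulate at both $a$ and $b$.

When $\lambda$ is Lebesgue measure and $S=w$ is continuous, we say that $(f,D)$ solves $(g,w)$. Then $D$ is $C^1$, and (S3) just says that $Z$ accumulates at both ends.

Given $x\in(0,1)$, a scale $r>0$ and an affine function $\ell$, define the *localized LSE* and its drift by
$$f(t)=\frac{\sqrt{nr}}\sigma(\hat\mu_n-\ell)(x+rt),\qquad g(t)=\frac{\sqrt{nr}}\sigma(\mu-\ell)(x+rt). \tag{2.2}$$
Note that $h_g(0)=h_n(\mu,x)/r$. Put $t_i=(x_i-x)/r$. Let $\lambda$ give mass $1/(nr)$ to each $t_i$. Let $S$ be the step function with $S(0)=0$ and jumps $\varepsilon_i/(\sigma\sqrt{nr})$ at the $t_i$.

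**Lemma 2.1.** *With $D(t)=(\sigma\sqrt{nr})^{-1}\sum_i(\hat\mu_n(x_i)-Y_i)(t-t_i)_+$, the pair $(f,D)$ solves $(g,\lambda,S)$.*

*Proof.* This is the characterization in [GJW01b, Lemma 2.6]. Adding a positive multiple of $(t-\cdot)_+$ to $f$ preserves convexity, so $D(t)\ge0$. At a kink, small negative multiples are also allowed, so $D(t)=0$. The residuals are orthogonal to affine functions, so $D$ vanishes outside the range of the $t_i$. ∎

Solutions are preserved when one affine function is added to both $f$ and $g$. They are also preserved by the rescaling
$$\sqrt r f(t+r\,\cdot),\quad \sqrt r g(t+r\,\cdot),\quad \frac{D(t+r\,\cdot)}{r^{3/2}},\quad \frac{\lambda(t+r\,\cdot)}r,\quad \frac{S(t+r\,\cdot)-S(t)}{\sqrt r}. \tag{2.3}$$

Integrals against $dS$ are defined by parts. Let $u<v$ lie in $Z$, and let $K$ be Lipschitz on $[u,v]$ with $K'$ of bounded variation. Integrating by parts twice gives
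$$\int_{[u,v]}Ke\,d\lambda-\int_{[u,v]}K\,dS=K(v)D'(v)-K(u)D'(u-)+\int_{(u,v)}D\,dK'. \tag{2.4}$$
Since $D'(u-)\le0\le D'(v)$,
$$\int_{[u,v]}Ke\,d\lambda\le\int_{[u,v]}K\,dS\qquad\text{if $K$ is concave and }K(u),K(v)\le0. \tag{2.5}$$
Similarly, if $[-d,d]\subset I$ and $T(t)=(d-|t|)_+$, then
$$\int Te\,d\lambda-\int T\,dS=D(d)+D(-d)-2D(0)\ge-2D(0). \tag{2.6}$$

## 3. Local rate of convergence

Write $\mathbb E_X$ for expectation given the design.

**Theorem 3.1.** *Let $\mu$ be convex, $x\in(0,1)$ and $h=h_n(\mu,x)$. There is an event $\mathcal A$, depending only on the design, with $\mathbb P(\mathcal A^c)\le Ce^{-nh/C}$. For the fixed design, $\mathcal A$ holds whenever $nh\ge C$. On $\mathcal A$ the following are true.*

*(i) We have*
$$\mathbb E_X\sup_{|y-x|\le h/2}|\hat\mu_n(y)-\mu(y)|^2\le\frac{C\sigma^2}{nh},\qquad \mathbb E_X\sup_{|y-x|\le h/4}|\hat\mu_n'(y)-\mu'(y)|^2\le\frac{C\sigma^2}{nh^3}.$$

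*(ii) For Gaussian errors there is a convex $\tilde\mu$ such that every estimator of the value at $x$ has mean squared error at least $\sigma^2/(Cnh)$, given the design, under $\mu$ or under $\tilde\mu$.*

Part (ii) is the regression form of the lower bound in [CL15]. We include it to show that (i) is sharp at each $\mu$.

Part (i) rests on a deterministic inequality. Call $\lambda$ *regular at $(t,r)$* if $|J|/2\le\lambda(J)\le2|J|$ for every bounded interval $J\subset I$ with
$$|J|\ge\kappa\Big(r+\sup_{s\in J}|s-t|\Big),\qquad \kappa=\frac1{250}.$$
We measure the noise by
$$N(t,r)=\sup_{s\in I}\frac{\sqrt r\,|S(s)-S(t)|}{r+|s-t|}.$$

**Proposition 3.1.** *Let $(f,D)$ solve $(g,\lambda,S)$. Suppose that $(t-r,t+r)\subset I$ and that $\lambda$ is regular at $(t,r)$. Then*
$$\sup_{|s-t|\le r/2}|f(s)-g(s)|\le C\Big\{\Delta_g(t,r-)+\frac{N(t,r)}{\sqrt r}\Big\}. \tag{3.1}$$
*If $r=h_g(t)$, then also*
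$$D(t)\le Cr^{3/2}\{1+N(t,r)\}^3. \tag{3.2}$$

**Lemma 3.1.** *In (2.2), suppose that $(x-r,x+r)\subset(0,1)$. Then $\lambda$ is regular at $(0,1)$ with probability at least $1-Ce^{-nr/C}$, and surely for the fixed design if $nr\ge C$. On this event $\mathbb E_XN(0,1)^2\le C$. If instead $S$ is Brownian motion, then $\mathbb EN(t,r)^6\le C$ for all $t,r$.*

The lemma is proved in Appendix A.1.

### 3.1 Proof of Proposition 3.1

By (2.3) we may take $t=0$, $r=1$ and $S(0)=0$. After subtracting a supporting line, $g\ge0=g(0)$. Write $N=N(0,1)$ and $\Delta=\Delta_g(0,1-)$, so that $g\le\Delta$ on $(-1,1)$. A concave $K$ has total variation at most $4\sup|K|$. Hence
$$\Big|\int_{[u,v]}K\,dS\Big|\le 6N\,(1+|u|\vee|v|)\sup_{[u,v]}|K|. \tag{3.3}$$

*Step I. If a gap $(u,v)$ meets $(-1,1)$ and has length $L\ge1/12$, then $e\le CN$ on $[u,v]$.*

By (S3), $u,v\in Z$. The function $e$ is concave on $[u,v]$. Suppose that its maximum $M$ is positive, and let $[p,q]=\{s\in[u,v]:e(s)\ge0\}$. Put $K(s)=(s-p)(q-s)/L^2$. Then (2.5) applies, $|K|\le1$, and $Ke\ge0$ throughout $[u,v]$.

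If $q-p\ge L/3$, then $e\ge M/3$ and $K\ge2/81$ on the middle third of $[p,q]$. Otherwise, by symmetry, assume $v-q\ge L/3$. Concavity gives $e(s)\le-M(s-q)/L$ for $s\ge q$. So $e\le-M/6$ and $K\le-1/36$ on $[v-L/6,v]$.

In both cases $Ke\ge M/216$ on an interval of length at least $L/9$. Also $1+|u|\vee|v|\le25L$. Regularity, (2.5) and (3.3) now give $ML\le CNL$.

*Step II. We have $f\le B:=\Delta+CN$ on $[-3/4,3/4]$.*

We claim that $e\le CN$ somewhere in $(3/4,1)$. If the first or last open third of this interval misses $Z$, Step I applies. Otherwise choose $u,v\in Z$ in these two thirds, and use (2.5) with $K(s)=(s-u)(v-s)$. Since $\int_{[u,v]}K\,d\lambda\ge1/C$, we get $\min_{[u,v]}e\le CN$.

The same holds in $(-1,-3/4)$. The assertion follows from $g\le\Delta$ and the convexity of $f$.

*Step III. We have $f\ge-C(\Delta+N)$ on $[-1/2,1/2]$.*

Suppose that $f(s_0)<-B$ with $|s_0|\le1/2$. By Step II and convexity, $f<0$ within distance $1/8$ of $s_0$. Choose points $u<-3/4$ and $v>3/4$ as in (S3), and apply (2.4) with $K=(-f)_+=f_+-f$.

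The boundary terms vanish. Since $f_+$ is convex, $\int D\,dK'\ge-\int D\,df'=0$. Also $Ke\le-K^2$, because $g\ge0$. Thus
$$\int_JK^2\,d\lambda\le\Big|\int_JK\,dS\Big|,$$
where $J$ is the closure of $\{s\in[u,v]:f(s)<0\}$.

The interval $J$ contains $s_0$ and has length $L\ge1/4$, and $K$ is concave on it. Let $M=\max_JK$. Then $K\ge M/2$ on an interval of length $L/2$. Hence $M^2L/16\le CNML$, so $-f(s_0)\le M\le CN$. Together with Step II, this proves (3.1).

*Step IV. The bound on $D$.*

Now $h_g(0)=1$, so $\Delta\le1$. Let $d=\operatorname{dist}(0,Z)$, and assume by symmetry that $-d\in Z$. On $[-d,d]$ we have $e\le B':=C(1+N)$. This follows from (3.1) if $d\le1/2$, and from Step I otherwise. The left derivative of $D$ at $-d$ is nonpositive, so (S1) gives $D'\le C(1+N)(1+d)$ on $[-d,0]$. Therefore
$$D(0)\le C(1+N)(1+d)^2. \tag{3.4}$$

It remains to bound $d$ when $d\ge2$. The function $k=B'-e$ is convex and nonnegative on $[-d,d]$. By (2.6), (3.3) and (3.4),
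$$\int Tk\,d\lambda\le C(1+N)d^2.$$
Since $[-2,2]\subset I$, we have $\Delta_g(0,1)=1$. Convexity then gives
$$k(d/2)+k(-d/2)-2k(0)=\Delta_g(0,d/2)\ge d/2.$$
So $k\ge d/4$ on $[d/2,3d/4]$ or on its reflection, and $\int Tk\,d\lambda\ge d^3/128$. Hence $d\le C(1+N)$, and (3.4) yields (3.2). ∎

### 3.2 Proof of Theorem 3.1

Use (2.2) with $r=h$ and with $\ell$ a supporting line of $\mu$ at $x$. Let $\mathcal A$ be the event in Lemma 3.1.

(i) On $[-1/2,1/2]$ we have $0\le g\le1$ and, by (3.1), $|f|\le C(1+N)$. By convexity, $|f'|+|g'|\le C(1+N)$ on $[-1/4,1/4]$. Now use $\mathbb E_XN^2\le C$.

(ii) Put $\rho=\sigma/\sqrt{nh}$. If $h<\min(x,1-x)$, obtain $\tilde\mu$ by replacing $\mu$ on $[x-h,x+h]$ with its chord. If $h=x$, let $\tilde\mu(y)=\mu(y)+\rho(x+h-y)_+/(2h)$. The case $h=1-x$ is symmetric.

In each case $\tilde\mu(x)-\mu(x)=\rho/2$ and $0\le\tilde\mu-\mu\le\rho\mathbf 1_{(x-h,x+h)}$. On $\mathcal A$ this gives $\sum_i(\tilde\mu-\mu)^2(x_i)\le4\sigma^2$. Le Cam's two-point bound finishes the proof. ∎

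## 4. Asymptotic distributions

Let $W$ be two-sided standard Brownian motion. By translation, we assume from now on that $0\in I$.

**Theorem 4.1 (The invelope).** *For every drift $g$ the following hold.*

1. *Almost surely $(g,W)$ has exactly one solution $(f^g,D^g)$. It is a measurable function of $W$.*
2. *For each fixed $t\in I$, almost surely $t\notin Z$.*
3. *Almost surely $Z$ is locally finite in $I$ and equals the set of kinks of $f^g$. For each $t\in I$, the expected number of points of $Z$ within $h_g(t)/5$ of $t$ is at most $C$.*
4. *For each $t\in I$, the laws of $f^g(t)$ and $(f^g)'(t)$ have no atoms.*

**Remark 1.** Put $Y(t)=\int_0^tW+\int_0^t\int_0^sg$ and $H=Y+D^g$. Then $H\ge Y$, $H''=f^g$ is convex, and $\int(H-Y)\,dH'''=0$. So $H$ is the invelope of $Y$, and by part 3 it is a cubic spline.

If $I=\mathbb R$ and $g(t)/|t|\to\infty$ as $|t|\to\infty$, condition (S3) is automatic. Indeed, if $f$ were affine on a half-line, then $e$, and hence $D$, would tend to $-\infty$ there. Taking $g(t)=(r+2)(r+1)t^r$ therefore proves Theorem 4.1 of [GS16].

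We write $g_n\to g$ if $g_n(t)\to g(t)$ in $(-\infty,\infty]$ for every real $t\notin\partial I$.

**Theorem 4.2 (Convergent drifts).** *Let $f_n,g_n$ be given by (2.2), where $\mu,x,r,\ell$ may all depend on $n$. Suppose that $nr\to\infty$ and $g_n\to g$ for a drift $g$. Then $f_n\Rightarrow f^g$ for locally uniform convergence on $I$, jointly with $f_n'(0)\Rightarrow(f^g)'(0)$.*

The main theorem removes the assumption that the drifts converge.

**Theorem 4.3 (All convex functions).** *Given $n,\mu,x$, let $h=h_n(\mu,x)$ and let $\ell$ be a supporting line of $\mu$ at $x$. Let $g_n$ be the drift in (2.2) with $r=h$. Denote by $F_{n,\mu,x}$ the distribution function of*
$$\Big(\frac{\sqrt{nh}}\sigma\{\hat\mu_n(x)-\mu(x)\},\ \frac{\sqrt{nh^3}}\sigma\{\hat\mu_n'(x)-\ell'\}\Big),$$
*and by $G_{n,\mu,x}$ that of $(f^{g_n}(0),(f^{g_n})'(0))$. Under (A),*
$$\lim_{m\to\infty}\ \sup_{n,\mu,x,\ell:\ nh\ge m}\ \|F_{n,\mu,x}-G_{n,\mu,x}\|_\infty=0.$$
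*Along any sequence with $nh\to\infty$, both coordinates and their reciprocals are $O_p(1)$.*

Let $\hat L$ be the length of the longest interval containing $x$ on which $\hat\mu_n$ is affine. The confidence interval below was proposed and calibrated for smooth $\mu$ in [DHS20].

**Corollary 4.1.** *For each $\alpha\in(0,1)$ there is a finite $c_\alpha$, depending only on $\alpha$, with the following property. Along every sequence $(\mu,x)$ with $nh_n\to\infty$, the interval*
$$\hat\mu_n(x)\pm c_\alpha\sigma(n\hat L)^{-1/2}$$
*has asymptotic coverage at least $1-\alpha$ for $\mu(x)$, and has length $O_p(\sigma/\sqrt{nh_n})$.*

### 4.1 Proofs of the results in this section

We use three lemmas, proved in Appendix A. Let $\mathcal G$ be the class of drifts with $g\ge0=g(0)$ and $h_g(0)=1$. It contains the drifts in Theorem 4.3.

**Lemma 4.1.** *If $g_n\to g$, then $h_{g_n}(t)\to h_g(t)$ for $t\in I$. Every sequence in $\mathcal G$ has a subsequence converging to a member of $\mathcal G$.*

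For $\psi\in L^2$ with compact support in $I$, write $\Psi(t)=\int_0^t\psi$.

**Lemma 4.2.** *For each drift $g$ there is a Borel set $\mathcal W$ of paths, of Wiener measure one, with the following property. If $w\in\mathcal W$, $(f_1,D_1)$ solves $(g,w+\Psi)$, and $(f_2,D_2)$ solves $(g,w)$, then*
$$\|f_1-f_2\|_{L^2(I)}\le\|\psi\|_2.$$
*If $\psi=0$, then also $D_1=D_2$.*

**Lemma 4.3.** *Let $g_n\to g$, and let $(f_n,D_n)$ solve $(g_n,\lambda_n,S_n)$. Suppose either that these are localized LSEs with $nr\to\infty$, or that $\lambda_n$ is Lebesgue measure and $S_n$ is Brownian motion. Then $(f_n,D_n,S_n)$ is asymptotically tight for locally uniform convergence on $I$. In every limit point $(f,D,W)$, the process $W$ is Brownian motion and $(f,D)$ almost surely solves $(g,W)$.*

*Proof of Theorem 4.1(1).* For large $n$, the functions $\bar g_n(t)=\inf_s\{g(s)+n|t-s|\}$ are finite and convex on $\mathbb R$, and $\bar g_n\to g$. Take the fixed design, standard normal errors, and
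$$x=\tfrac12,\qquad r=n^{-1/2},\qquad \ell=0,\qquad \mu(y)=(nr)^{-1/2}\,\bar g_n\big((y-x)/r\big). \tag{4.1}$$
Lemma 4.3 produces a solution $(f,D)$ of $(g,W)$ on some probability space. By Lemma 4.2 it is the only one. The conditional law of $(f,D)$ given $W$ is therefore a point mass, which gives measurability. Parts 2–4 are proved in Appendix A.5. ∎

*Proof of Theorem 4.2.* By Lemma 4.3 and uniqueness, $(f_n,D_n)\Rightarrow(f^g,D^g)$. By Theorem 4.1(2), $f^g$ is almost surely differentiable at $0$. One-sided derivatives of convergent convex functions converge at such a point. ∎

The same proof shows that
$$g_n\to g\quad\text{implies}\quad\big(f^{g_n},D^{g_n},(f^{g_n})'(0)\big)\Rightarrow\big(f^g,D^g,(f^g)'(0)\big). \tag{4.2}$$

*Proof of Theorem 4.3.* Take any sequence with $nh\to\infty$. By Lemma 4.1, every subsequence has a further subsequence along which $g_n\to g\in\mathcal G$. By Theorem 4.2 and (4.2), both laws then converge to that of $(f^g(0),(f^g)'(0))$.

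By Theorem 4.1(4), the limit has a continuous distribution function. Hence both sequences of distribution functions converge to it uniformly. Its coordinates are finite and almost surely nonzero, which gives the last assertion. ∎

*Proof of Corollary 4.1.* Along such a subsequence, use Skorohod's representation to make $(f_n,D_n)$ converge almost surely. Let $(u^g,v^g)$ be the gap of $D^g$ containing $0$. On each compact subinterval of it, $D_n>0$ eventually, so $f_n$ is affine there. Both endpoints are kinks of $f^g$, so $f_n$ has kinks approaching them. Thus $\hat L/h\to v^g-u^g\in(0,\infty)$, which gives the length bound. Moreover,
$$\sqrt{n\hat L}\,\{\hat\mu_n(x)-\mu(x)\}/\sigma\Rightarrow Q^g:=\sqrt{v^g-u^g}\,f^g(0).$$
The same argument with (4.2) shows that $\{Q^g:g\in\mathcal G\}$ is tight. Choose $c_\alpha$ so that $\sup_{g\in\mathcal G}\mathbb P(|Q^g|\ge c_\alpha)\le\alpha$. ∎

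## 5. Limits for a fixed regression function

Let $\ell$ be a supporting line of $\mu$ at $x$, and put $\nu(t)=(\mu-\ell)(x+t)$. Each of the following is a direct case of Theorem 4.2.

**(a) Power behavior.** Suppose that $\nu(t)=g(t)+o(|t|^\alpha)$, where $g(t)=c_+t_+^\alpha+c_-t_-^\alpha$, $\alpha\ge1$, $c_\pm\ge0$ and $c_++c_->0$. Taking $r=(\sigma^2/n)^{1/(2\alpha+1)}$ gives
$$\Big((n/\sigma^2)^{\frac\alpha{2\alpha+1}}\{\hat\mu_n(x)-\mu(x)\},\ (n/\sigma^2)^{\frac{\alpha-1}{2\alpha+1}}\{\hat\mu_n'(x)-\ell'\}\Big)\Rightarrow\big(f^g(0),(f^g)'(0)\big).$$
Even integers $\alpha$ with $c_+=c_-$ are the cases of [GJW01b] and [GS16], now under finite variance. The cases $\alpha=1$ and $c_+c_-=0$ include the endpoints considered in [CW16]. Here there is no iterated logarithm, and there is a limit law.

**(b) Affine pieces.** Let $(a,b)\ni x$ be a maximal open interval on which $\mu$ is affine. With $r=1$, the limiting drift is $0$ on $(a-x,b-x)$. The rate is $n^{-1/2}$.

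**(c) Infinitely flat points.** If $\nu(t)=e^{-1/|t|}$ near $0$, then $h_n\sim2/\log n$. With $r=h_n$, the limiting drift is $0$ on $(-1,1)$. The rate is $\sqrt{\log n/n}$.

**(d) The boundary layer.** Suppose that $\mu''$ is bounded near $0$, and let $x=x^{(n)}$ satisfy $nx\to\infty$ and $nx^5\to0$. With $r=x$, the limiting drift is $0$ on $(-1,\infty)$. The rate is $(nx)^{-1/2}$.

**Remark 2.** Brownian scaling in (a) gives the constants stated in [DHS20]. In the arXiv version of [GS16], the powers of $\sigma$ in $d_1$ and $d_2$ should read $2r$ and $2r-2$. The limits in its Theorem 4.4 need the factors $(b-a)^{-1/2}$ and $(b-a)^{-3/2}$.

Power drifts are the only ones that give a limit on the whole line.

**Theorem 5.1.** *Fix $\mu$, $x$ and $\ell$, where $\mu$ is not affine on any neighborhood of $x$. Let $f_n$ be given by (2.2) with $r=h_n$. Then $f_n$ converges in law, locally uniformly on $\mathbb R$, if and only if there are $\alpha\ge1$ and $p\in[0,1]$ such that*
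$$\gamma_h(t):=\frac{\nu(ht)}{\nu(h)+\nu(-h)}\longrightarrow g(t)=p\,t_+^\alpha+(1-p)\,t_-^\alpha\qquad(h\downarrow0,\ t\in\mathbb R).$$
*The limit is then $f^g$.*

*Proof.* Here $h_n\downarrow0$, and $\nu(h_n)+\nu(-h_n)=\sigma/\sqrt{nh_n}$ for large $n$. So $g_n=\gamma_{h_n}$, and sufficiency follows from Theorem 4.2. Since $\{\nu(h)+\nu(-h)\}/h$ is nondecreasing, we also have $1\le h_n/h_{n+1}\le(1+1/n)^{1/3}$.

Conversely, suppose that $f_n\Rightarrow F$. We first show that every limit point $g\in\mathcal G$ of $(g_n)$ has $I=\mathbb R$. Suppose, say, that $b<\infty$, and apply (2.6) with $d=2b$. Along the subsequence,
$$\int Tg_n\,d\lambda_n\le2D_n(0)+\int Tf_n\,d\lambda_n-\int T\,dS_n=O_p(1).$$
This is impossible, since $g_n\ge0$ and $g_n\to\infty$ uniformly on $[5b/4,3b/2]$.

Thus $(g_n)$ is relatively compact for locally uniform convergence on $\mathbb R$. Because $h_n/h_{n+1}\to1$, the same holds for $(\gamma_h)$ as $h\downarrow0$, with the same set $\mathcal L$ of limit points. For every $g\in\mathcal L$, the process $f^g$ has the law of $F$.

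Fix $g=\lim_k\gamma_{\eta_k}\in\mathcal L$ and $s>1$. Let $g_s\in\mathcal L$ be a limit point of $\gamma_{\eta_k/s}$. Then $g(t)=g_s(st)/c_s$, where $c_s=\Delta_{g_s}(0,s)\ge s$. For any $\delta>0$, (3.1) gives
$$\Big|\frac{f^{g_s}(st)}{c_s}-g(t)\Big|\le C\Big\{\Delta_g(t,\delta)+\frac{N(st,s\delta)}{c_s\sqrt{s\delta}}\Big\}.$$
Let $s\to\infty$ and then $\delta\downarrow0$. We obtain $F(st)/c_s\to g(t)$ in probability. Since $g(1)+g(-1)=1$,
$$\frac{F(st)}{F(s)+F(-s)}\to g(t)\quad\text{in probability}.$$

The left side does not depend on $g$, so $\mathcal L=\{g\}$. Consequently $g(st)=g(t)\Delta_g(0,s)$ for all $s>0$. The function $\Delta_g(0,\cdot)$ is then multiplicative and convex, and vanishes at $0$. It therefore equals $s^\alpha$ with $\alpha\ge1$. Take $p=g(1)$. ∎

**Remark 3.** Theorem 5.1 concerns the whole process under the normalization $h_n$. We do not claim the converse for the single coordinate $f_n(0)$. When the condition fails, Theorem 4.3 still applies.

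## Appendix A. Proofs

We use the following consequence of scaling and the zero–one laws:
$$\limsup s^{-3/2}\int_0^sW>0\quad\text{a.s., both as }s\downarrow0\text{ and as }s\to\infty. \tag{A.1}$$

### A.1 Proof of Lemma 3.1

For the fixed design, regularity follows by counting points. For the random design, fix $k\ge0$ and consider the intervals $J$ in the definition of regularity with $2^k\le1+\sup_J|s|<2^{k+1}$. If there are any, cut $I\cap[-2^{k+1},2^{k+1}]$ into at most $C$ equal cells, with length between $\kappa2^k/40$ and $\kappa2^k/20$.

All these $J$ satisfy the required bounds if each cell has mass between $3/4$ and $5/4$ times its length. By Chernoff's bound, this fails with probability at most $C\exp(-2^knr/C)$. Sum over $k$; the claim is trivial when $nr<1$.

On the regular event, Doob's inequality on each side of $0$ gives
$$\mathbb E_XN(0,1)^2\le C\sum_{k\ge0}4^{-k}\,\mathbb E_X\sup_{s\in I,\,|s|\le2^k}S(s)^2\le C\sum_{k\ge0}2^{-k}.$$
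The Brownian bound follows in the same way with sixth moments. ∎

### A.2 Proof of Lemma 4.1

The function $r\mapsto\sqrt r\,\Delta_g(t,r)$ is strictly increasing wherever it is positive and finite. So it is less than $1$ for $r<h_g(t)$ and greater than $1$ for $r>h_g(t)$. When $t\pm r\notin\partial I$, these strict inequalities hold for $g_n$ eventually. This proves the first claim.

Members of $\mathcal G$ are monotone on each half-line and bounded by $1$ on $(-1,1)$. Helly's theorem gives a pointwise convergent subsequence, with a convex limit taking values in $[0,\infty]$. Let $g$ be its restriction to the interior of the set where it is finite. The preceding argument gives $h_g(0)=1$. ∎

### A.3 Proof of Lemma 4.2

For large $k$, put $A_k^+=[2^k,2^{k+1}]$ if $b=\infty$, and $A_k^+=[b-2^{1-k},b-2^{-k}]$ otherwise. Define $A_k^-$ similarly at $a$. By (2.1), $h_g\le C|A_k^\pm|$ on $A_k^\pm$ for large $k$. Let
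$$R_k(w)=\sum_\pm\frac1{|A_k^\pm|}\int_{A_k^\pm}\{1+N(t,h_g(t))\}^6\,dt,\qquad \mathcal W=\{w:\liminf_kR_k(w)<\infty\},$$
where $N$ is computed from $w$. By Lemma 3.1 and Fatou's lemma, $\mathcal W$ has probability one.

Fix $w\in\mathcal W$, and put $\Phi=D_1-D_2$ and $\delta=f_1-f_2$. Then $\Phi''=\delta-\psi$. Adding $\Psi$ to $w$ changes each $N(t,r)$ by at most $\|\psi\|_2$. So (3.2) shows that
$$V_k:=\sum_\pm|A_k^\pm|^{-4}\int_{A_k^\pm}\Phi^2\quad\text{satisfies}\quad\liminf_kV_k<\infty. \tag{A.2}$$
By (S2), as measures,
$$\Phi\,d\delta'=-D_1\,df_2'-D_2\,df_1'\le0. \tag{A.3}$$

Choose a smooth cutoff $\chi=\chi_k$ with values in $[0,1]$, equal to $1$ between $A_k^-$ and $A_k^+$ and to $0$ beyond them. We may require $|\chi^{(j)}|\le C|A_k^\pm|^{-j}$ on $A_k^\pm$ for $j=1,2$. Take $k$ so large that $\psi=0$ on $A_k^\pm$. Set
$$X=\|\chi^2\delta\|_2,\qquad P=\|\chi\chi'\Phi'\|_2,\qquad U=\|(\chi'^2+\chi|\chi''|)\Phi\|_2\le C\sqrt{V_k}.$$
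By (A.3), $\int(\chi^4\Phi)''\delta\le0$. Expanding the derivative and using Cauchy–Schwarz gives $X\le\|\psi\|_2+8P+12U$. Also
$$P^2=-\int\Phi\,(\chi^2\chi'^2\Phi')'\le UX+2UP,$$
so $P\le\sqrt{UX}+2U$. Combining the two bounds,
$$X\le\|\psi\|_2+8\sqrt{UX}+28U. \tag{A.4}$$
By (A.2), $X$ is bounded along a subsequence. Hence $\delta\in L^2(I)$.

This improves (A.2) to $V_k\to0$, as follows.

* If $b=\infty$, then $\Phi''\in L^2$ implies $\Phi'(t)=o(t^{1/2})$ and $\Phi(t)=o(t^{3/2})$.
* If $b<\infty$, then $\Phi$ and $\Phi'$ have finite limits at $b$. Both limits vanish, since otherwise $V_k\to\infty$. Cauchy–Schwarz then gives $\Phi(t)=o((b-t)^{3/2})$.

The same holds at $a$. Letting $k\to\infty$ in (A.4) gives $\|\delta\|_2\le\|\psi\|_2$.

If $\psi=0$, then $\Phi$ is affine. It is nonpositive at zeros of $D_1$ and nonnegative at zeros of $D_2$. Both sets accumulate at $b$, so $\Phi=0$. ∎

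### A.4 Proof of Lemma 4.3

*Tightness.* The distribution functions of $\lambda_n$, centered at $0$, converge locally uniformly in probability to the identity. The errors remain i.i.d. when ordered by the design. So Donsker's theorem gives $S_n\Rightarrow W$.

Fix $t\in I$. By Lemmas 4.1 and 3.1, Proposition 3.1 applies at $(t,h_{g_n}(t))$ with probability tending to one. Hence $D_n(t)=O_p(1)$, and $f_n$ is bounded in probability on a neighborhood of $t$. Convexity makes $(f_n)$ tight.

By (S1), $f_n$, $\lambda_n$ and $S_n$ determine $D_n$ up to an affine function. Its values at two points control that function. So $(D_n)$ is tight too.

*Conditions (S1) and (S2).* Pass to an almost surely convergent representation of a subsequence. Then (S1) passes to the limit. If $D>0$ on a compact interval, then eventually $D_n>0$ and $f_n$ is affine there. This gives (S2). By (3.2) and Lemma 3.1,
$$\text{the family }\{D(t)/h_g(t)^{3/2}:t\in I\}\text{ is tight.} \tag{A.5}$$

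*Condition (S3).* We treat the endpoint $b$. Work on the event that $Z$ misses some interval $(u,b)$, so that $e$ is concave there.

Suppose that $b=\infty$. Put $V(t)=\int_0^tW$, so that $(D+V)''=e$. By (A.5) and (2.1), $(D+V)(t)=O_p(t^{3/2})$. Hence $(D+V)(t_k)/t_k^2\to0$ almost surely along a deterministic sequence $t_k\to\infty$.

The concave function $e$ has a limit in $[-\infty,\infty]$, which must therefore be $0$. A concave function with limit $0$ at infinity is nonpositive. Thus $D+V$ is concave on $(u,\infty)$, and $V\le D+V$ is bounded above there by an affine function. By (A.1), this has probability zero.

Suppose that $b<\infty$. Put $V(t)=\int_t^b\{W(b)-W(s)\}\,ds$. Again $(D+V)''=e$, and now $(D+V)(t)=O_p((b-t)^{3/2})$. Hence $(D+V)(t_k)=o(b-t_k)$ almost surely along a deterministic sequence $t_k\uparrow b$.

By concavity, $e\le2M$ near $b$ for some finite random $M$. The function $D+V-M(b-t)^2$ is then concave near $b$, and is $o(b-t_k)$ along the sequence. It is therefore nonpositive near $b$. So $V(t)\le M(b-t)^2$ near $b$, which by (A.1) has probability zero. ∎

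### A.5 Proof of Theorem 4.1, parts 2–4

Let $\mathcal W_0\subset\mathcal W$ be a Borel set of probability one on which the solution exists and is a Borel function of the path. Write $f[w]$ for its first component.

For $\psi\ne0$ we have $W=W^\perp+\xi\Psi$, where $\xi$ is a nondegenerate Gaussian variable independent of $W^\perp$. This lets us apply Fubini's theorem along lines in the direction $\Psi$.

*Part 2.* If $D(t)=0$, then $D'(t)=0$. So (S1) gives
$$\int_0^s\{W(t+y)-W(t)\}\,dy\le\int_0^s(s-y)\,e(t+y)\,dy=O(s^2)\qquad(s\downarrow0).$$
By (A.1), this has probability zero.

*Part 3: counting kinks.* Consider the Gaussian model (4.1). Rescale it by (2.3) at $(t,h_{g_n}(t))$, and subtract a supporting line.

The fitted vector is a Lipschitz function of the responses. It equals $\Pi Y$, where $\Pi$ is the orthogonal projection onto linear splines whose knots are the kinks of the LSE ([MW00, Proposition 1], [GS16, Proposition 2.1]). There are finitely many possible kink sets, so its Jacobian is $\Pi$ almost everywhere. Stein's identity gives
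$$\mathbb E\,\varepsilon_i\{\hat\mu_n(x_i)-\mu(x_i)\}=\mathbb E\,\Pi_{ii}.$$

Let $k_n$ be the number of kinks in $J=[-1/4,1/4]$. If $k_n\ge3$, the hat functions on consecutive triples of these kinks span a subspace of the range of $\Pi$. It has dimension $k_n-2$, and its members are supported in $J$. Since $\Pi$ dominates the projection onto this subspace, $\sum_{t_i\in J}\Pi_{ii}\ge k_n-2$.

Let $\chi$ be the trapezoid equal to $1$ on $J$ and to $0$ off $[-1/2,1/2]$. As all $\Pi_{ii}\ge0$,
$$\mathbb Ek_n-2\le\mathbb E\sum_i\chi(t_i)\Pi_{ii}=\mathbb E\int\chi e\,dS.$$
On $[-1/2,1/2]$, both $f$ and $g$ are convex and bounded by $C(1+N)$, by (3.1). So $\chi e$ has total variation at most $C(1+N)$. The right side is thus at most $C\,\mathbb E\{N(1+N)\}\le C$.

Under locally uniform convergence, every point of $\operatorname{supp}df'$ is a limit of kinks of $f_n$. By Fatou's lemma, the expected number of points of $\operatorname{supp}d(f^g)'$ within $h_g(t)/5$ of $t$ is at most $C$. Countably many such neighborhoods cover $I$, so this support is locally finite. Each of its points is therefore a kink.

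*Part 3: every touch point is a kink.* Fix rationals $p<q$ in $I$. Let $E$ be the set of $w\in\mathcal W_0$ for which $f$ is affine on $(p,q)$ and $D$ has a zero there. Choose a smooth $\varphi\ge0$ that is positive exactly on $(p,q)$, and put $\psi=-\varphi''$.

If $w\in E$ and $\theta>0$, then $(f,D+\theta\varphi)$ solves $(g,w+\theta\Psi)$, and $D+\theta\varphi$ has no zero in $(p,q)$. By uniqueness, $w+\theta\Psi\notin E$. So each line in the direction $\Psi$ meets $E$ at most once, and $\mathbb P(E)=0$. Taking the union over $p,q$ gives $Z=\operatorname{supp}df'$ almost surely.

*Part 4.* The argument follows the idea of the Bouleau–Hirsch criterion [BH91]. We may take $t=0$. Let $\Lambda(f)=\int\omega f$, where $\omega$ is bounded with compact support in $I$. Fix $c\in\mathbb R$, and let $E=\{w\in\mathcal W_0:\Lambda(f[w])=c\}$.

Choose nonzero compactly supported functions $\psi_j$ that are dense in $L^2(I)$. By Fubini's theorem and Lebesgue's density theorem, almost every $w\in E$ has the following property: for every $j$, there are arbitrarily small $\theta\ne0$ with $w+\theta\Psi_j\in E$.

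Fix such a $w$, and let $\psi$ be a hat function on three consecutive kinks of $f=f[w]$. For small $|\theta|$ the function $f+\theta\psi$ is convex, so $(f+\theta\psi,D)$ solves $(g,w+\theta\Psi)$. Choose such a $\theta\neq0$ with $w+\theta\Psi_j\in E$. Lemma 4.2 gives
$$|\theta\Lambda(\psi)|=\big|\Lambda(f+\theta\psi)-\Lambda(f[w+\theta\Psi_j])\big|\le|\theta|\,\|\omega\|_2\,\|\psi-\psi_j\|_2.$$
Since $j$ is arbitrary, $\Lambda(\psi)=0$. This holds almost surely on $E$, simultaneously for all such hat functions.

By parts 2 and 3 and (S3), almost surely there are consecutive kinks $u<0<v<v'$ and a rational $\rho>0$ with $[-\rho,\rho]\subset(u,v)$. For functions affine on $[-\rho,\rho]$, the weights
$$\omega_0(s)=\frac1{2\rho}\mathbf 1_{\{|s|\le\rho\}},\qquad \omega_1(s)=\frac{3s}{2\rho^3}\mathbf 1_{\{|s|\le\rho\}}$$
return the value and the slope at $0$. The hat function on $u,v,v'$ has nonzero value and nonzero slope at $0$. Applying the previous paragraph to these countably many weights gives $\mathbb P(f^g(0)=c)=\mathbb P((f^g)'(0)=c)=0$. ∎
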